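\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{construction}[proposition]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\SHS}{\mathcal{SH}^{S^1}\!}
\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\eps}{\varepsilon}
\let\scr=\mathcal

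\title{An irrational, $\P^1$-stably contractible form of affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth affine variety $X$ over $\Q(\eps)$ which becomes an affine space over a quadratic extension, and also over a cubic extension, but which has infinitely many $R$-equivalence classes.
Thus a form of affine space need not be stably rational, or even $\A^1$-connected.

The motivic space $\P^1 \wedge X$ is contractible, whereas no simplicial suspension of $X$ is.
Hence $\Gm$-stabilization is not conservative on connective $S^1$-spectra, which settles a question left open by Bachmann and Yakerson.
We also show that this conservativity fails over every perfect field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The core of this article is \S\ref{sec:form}, where we write down an affine variety and study its rational points.
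That section needs only classical algebraic geometry, collected in \S\ref{sec:prelim}.
In \S\ref{sec:app} we work out the consequences for motivic homotopy theory.
We start with these, since they are where the question came from.

\subsection{Conservativity in weight zero}
Let $k$ be a perfect field.
Pointed motivic spaces \cite{MV} are stabilized in two steps,
\[ \Spc(k)_* \xrightarrow{\Sigma^\infty_{S^1}} \SHS(k) \xrightarrow{\sigma^\infty} \SH(k), \]
by inverting first $S^1$ and then $\Gm$.
The first step behaves much as in topology \cite{Morel}.
One would like to know how much is lost in the second.
Bachmann \cite{Bac} showed that $\sigma^\infty$ is conservative on connective spectra which are built from $d$-fold $\Gm$-suspensions, with $d=1$ in characteristic zero and $d=3$ in general.
The Freudenthal theorem of Asok--Bachmann--Hopkins \cite{ABH} likewise concerns objects of positive weight.

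Varieties do not in general have positive weight.
Whether $\sigma^\infty$ is conservative on all connective spectra was left open in \cite[\S1]{BY}, where it is judged unlikely.
There were two warning signs: some strictly homotopy invariant sheaves admit no transfers \cite{Lev}, and $\SH(k)$ sees zero-cycles of degree one rather than rational points \cite{AH1,AH2}.
On the other hand, the Koras--Russell threefolds of the first kind were shown to be $\P^1$-stably contractible \cite{HKO}, and then turned out to be $\A^1$-contractible \cite{DF}.
We show that conservativity fails, already for a smooth affine variety.

\begin{theorem} \label{thm:intro-motivic}
\begin{enumerate}
\item Over $k=\Q(\eps)$ there is a pointed smooth affine variety $X$ such that $\P^1 \wedge X$ is contractible, but the abelian group $\underline{\pi}_0(\Sigma^\infty_{S^1} X)(k)$ has infinite rank.
\item Over every perfect field there is a compact pointed motivic space $\scr X$ with $\P^1 \wedge \scr X \simeq *$ and $\Sigma^\infty_{S^1} \scr X \ne 0$.
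\end{enumerate}
\end{theorem}
\begin{proof}
See Corollary \ref{cor:suspension} and Theorem \ref{thm:all-fields}.
\end{proof}

Taking simplicial suspensions, we see that no connectivity hypothesis can replace the hypothesis on weights in the conservativity theorem of \cite{Bac}.

\subsection{Forms of affine space}
The variety in Theorem \ref{thm:intro-motivic}(1) is geometrically as simple as a variety can be.
Over a field $k$ of characteristic zero, a \emph{form of $\A^n$} is a $k$-variety which becomes isomorphic to $\A^n$ over $\bar k$.
Forms of $\A^1$ are trivial, and so are forms of $\A^2$ by a theorem of Kambayashi \cite{Kam}.
The case $n \ge 3$ is a classical problem about affine space; see \cite{Kra}, and \cite{Sah} for a recent account in which it is listed as open.

One may ask for much less than triviality, for example that every form be stably rational.
This is a weak requirement: it is met by any counterexample to cancellation, such as that of \cite{OAI}.
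Weaker still is the requirement that any two rational points be \emph{$R$-equivalent}, i.e. joined by a chain of rational curves, on a smooth compactification.
Our main result is that even this fails.

\begin{theorem} \label{thm:intro-form}
Let $k = \Q(\eps)$.
There is a smooth affine $k$-variety $X$ with the following properties.
\begin{enumerate}
\item $X$ becomes isomorphic to an affine space over $k(\sqrt{-3})$, and also over $k(\sqrt[3]{2})$.
\item The points of $X(k)$ fall into infinitely many $R$-equivalence classes on a smooth compactification of $X$.
\end{enumerate}
In particular $X$ is not stably rational, not retract rational and not $\A^1$-connected.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:main} to an elliptic curve of positive rank, and use \S\ref{subsec:R}.
\end{proof}

The dimension of $X$ is large, and we have not tried to lower it.
The proof of (2) uses the $\eps$-adic valuation, so it gives no example over a number field.
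We also do not know if a form of affine space can have no rational points at all.

\subsection{From quadrics to forms}
Let $E = k(\sqrt[3]{2})$ and let $h$ be the sum of eight squares.
We consider an equation $h(u) = f$, where $u \in E^8$ and $f$ is a polynomial with coefficients in $E$ on an affine space over $k$.
Geometrically this is a system of three conjugate equations
\[ x_i \cdot y_i = f_i, \qquad x_i, y_i \in \A^4, \quad i = 1,2,3. \]
The fibers of the projection to $(x_1,x_2,x_3)$ are governed by the intersections of the hypersurfaces $f_i = 0$.
If all these intersections were affine spaces, then by a theorem of Asanuma the total space would be stably an affine space.
We choose $f$ such that each intersection is an affine space together with some unwanted components.
Over the unwanted components we delete Lagrangian subspaces of the quadrics.
This can be done over $k$, because the unwanted triple points are not real.

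On $k$-points, the three conjugates of a coordinate all have the same valuation.
This allows a nonlinear term of $f$ to dominate along a ``wall'', where it forces $f$ to be negative.
No rational curve can cross the wall.
Over $E$ the conjugates become independent and the wall disappears.

Several ideas here are borrowed.
The interplay between a cubic extension and its discriminant comes from the conic bundles of \cite{CTC} and \cite{BCSS}.
Making a quadric contractible by deleting a linear subspace goes back to Winkelmann \cite{Win} and Asok--Doran \cite{AD}.
The use of stable triviality to put exotic structures on affine space is due to Asanuma \cite{Asa87,Asa99}.
Producing $R$-equivalence classes by degenerating to a sum of squares is a device of Koll\'ar \cite{Kol}, who applied it to quartic hypersurfaces.

\subsection{Notation and conventions}
Outside of \S\S\ref{subsec:transfer} and \ref{subsec:all-fields} we put $k = \Q(\eps)$, with $\eps$ an indeterminate.
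We write $\theta = \sqrt[3]{2}$ and
\[ E_0 = \Q(\theta) \subset \R, \qquad L_0 = \Q(\sqrt{-3}), \qquad N_0 = E_0L_0 \subset \CC, \]
and we denote by $E, L, N$ the composita of these fields with $k$.
The conjugates of $z \in E_0$ are $z_1 = z$, $z_2$ and $z_3 = \bar z_2$.
The group $\mathrm{Gal}(N_0/\Q) = S_3$ permutes the indices.
The fields $E_0$ and $L_0$ are fixed by $(23)$ and $(123)$, respectively.
Weil restriction is denoted by $\Res$.

\section{Preliminaries} \label{sec:prelim}

\subsection{Affine fibrations}
By the Quillen--Suslin theorem, a torsor under a vector bundle on an affine space is again an affine space.
We use this without further comment.

An \emph{affine fibration} is a flat affine morphism of finite type whose fiber over every point of the base, closed or not, is an affine space of fixed dimension $r$ over the residue field.

\begin{theorem}[Asanuma] \label{thm:asanuma}
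Let $F$ be a field and $Y \to \A^d_F$ an affine fibration.
Then for some $m$ there is an isomorphism $Y \times \A^m \simeq \A^d \times \A^{r+m}$ over $\A^d_F$.
\end{theorem}
\begin{proof}
Put $A = \scr O(\A^d_F)$.
By \cite[Theorem 3.4]{Asa87}, for some $m$ the $A$-algebra $\scr O(Y \times \A^m)$ is the symmetric algebra of a projective module of rank $r$ over $A[t_1, \dots, t_m]$.
This module is free.
\end{proof}

\subsection{Cayley numbers} \label{subsec:cayley}
Let $V$ be the algebra of Cayley numbers over $\Q$.
Its norm form $h$ is the sum of eight squares.
In a number field without real places $-1$ is a sum of four squares, by a theorem of Siegel, and so the Pfister form $h$ is hyperbolic over such a field \cite[Chapters X and XI]{Lam}.

Let $\scr C = \{c \ne 0,\ h(c) = 0\}$ be the punctured null cone, a smooth variety of dimension $7$.
For $c \in \scr C$ the subspace
\[ \Lambda(c) = \{u \in V \mid uc = 0\} \]
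is Lagrangian, i.e. totally isotropic of dimension $4$.
By triality,
\[ \Spin(h) = \{(g,g',g'') \in \SO(h)^3 \mid g''(uc) = g(u)g'(c) \text{ for all } u,c\}, \]
and each projection to $\SO(h)$ is a central isogeny \cite[Chapter 3]{SV}.
We let $\Spin(h)$ act on $V$ through $g$ and on $\scr C$ through $g'$.
Then $c \mapsto \Lambda(c)$ is equivariant.

\begin{lemma} \label{lemm:straighten}
Let $F$ be a field of characteristic zero over which $h$ is hyperbolic, $T$ an affine $F$-scheme of finite type and dimension $\le 1$, and $c: T \to \scr C$ a morphism.
Then there are a point $c_0 \in \scr C(F)$ and morphisms $r: T \to \A^m_F$ and $g: \A^m_F \to \Spin(h)_F$ such that $c = g(r)c_0$.
\end{lemma}
\begin{proof}
Choose coordinates $(x,y) \in \A^4 \times \A^4$ in which $\scr C$ is given by $x \cdot y = 0$.
The locus $x_1 = x_2 = 0$ has codimension $2$ in $\scr C$.
The group $\Spin(h)_F$ acts transitively on $\scr C$, and its rational points are dense.
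After translating $c$ by a general rational point we may thus assume that $c$ misses this locus, i.e. that $(x_1,x_2)$ is unimodular on $T$.
Using elementary matrices in $\mathrm{SL}_4 \subset \SO(h)$ we can then make $x_3 = 1$, and next $x = (0,0,1,0)$.
Now $y_3 = 0$, so a transformation $y \mapsto y + Mx$ with $M$ alternating makes $y=0$.
These operations are products of $\scr O(T)$-points of one-parameter unipotent subgroups of $\SO(h)$, and such subgroups lift to $\Spin(h)$.
\end{proof}

The point of the lemma is that $r$, and hence $g(r)$ and $c$, extend along any closed immersion of affine schemes.

\subsection{$R$-equivalence} \label{subsec:R}
Let $\bar X$ be a smooth projective variety over a field of characteristic zero, and $F$ an extension field.
Then $\bar X(F)/R$ is the quotient of $\bar X(F)$ by the equivalence relation generated by $\varphi(0) \sim \varphi(\infty)$, for $\varphi: \P^1_F \to \bar X$.
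If $\bar X$ is retract rational, for example stably rational, then this set has one element \cite[Theorem 2.3.6]{AM}.

\subsubsection{Birational sheaves} \label{subsec:birational}
A presheaf on smooth varieties is \emph{birational} if it takes disjoint unions to products and dense open immersions to isomorphisms.
A birational presheaf of abelian groups $M$ inverts two parallel arrows in every Nisnevich square with connected base.
It is therefore a Nisnevich sheaf without higher cohomology.
If $M$ is also $\A^1$-invariant then it is strictly homotopy invariant, and so defines an object of $\SHS(k)$.

By \cite[Theorem 6.1.7]{AM} there is a birational, $\A^1$-invariant sheaf of sets with value $\bar X(k(U))/R$ on a connected smooth variety $U$, together with the evident map from $\bar X$.
Hence if $X \subset \bar X$ is open, then $X(k) \to \bar X(k)/R$ factors through the $\A^1$-connected components of $X$.

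\subsubsection{Puiseux series} \label{subsec:puiseux}
Let $K = \bigcup_m \Q((\eps^{1/m}))$, with the valuation $v$ normalized by $v(\eps) = 1$.
Put $v(0) = +\infty$ and $v(\infty) = -\infty$.
We order $K$ and $K_E = E_0 \otimes_\Q K$ by the sign of the leading coefficient.

For $r \in \Q$, let $v_r$ be the valuation of $K(s)$ given on polynomials by
\[ v_r\Big(\sum a_n s^n\Big) = \min_n\, (v(a_n) + nr). \]
If $v_r(\psi) \ge 0$, then $\psi(\eps^r s)$ has a reduction $\psi_r \in \Q(s)$.
The following facts about $\psi \in K(s)^\times$ can be read off from the formula.
\begin{enumerate}
\item[(G1)] The function $r \mapsto v_r(\psi)$ is continuous and piecewise affine, with finitely many pieces and rational coefficients.
It tends to $v(\psi(0))$ as $r \to +\infty$, and to $v(\psi(\infty))$ as $r \to -\infty$.
\item[(G2)] For all but finitely many $b \in \Q$ we have $v(\psi(\eps^r b)) = v_r(\psi)$.
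If $v_r(\psi) \ge 0$, then for all but finitely many $b$ the element $\psi(\eps^r b)$ reduces to $\psi_r(b)$.
\item[(G3)] If $v_r(\psi) = 0$, then the slope immediately to the right of $r$ is the order of $\psi_r$ at $s=0$.
\end{enumerate}

\section{An irrational form of affine space} \label{sec:form}
This section is devoted to the following more precise version of Theorem \ref{thm:intro-form}.

\begin{theorem} \label{thm:main}
Let $W$ be a projective variety over $\Q$ such that every morphism $\P^1_\Q \to W$ is constant.
There are a smooth affine variety $X$ over $k = \Q(\eps)$ and a smooth compactification $\bar X$ such that
\begin{enumerate}
\item $X_L \simeq \A^n_L$ and $X_E \simeq \A^n_E$, and
\item there is a map $\spe: \bar X(k)/R \to W(\Q) \amalg \{*\}$ which is surjective on the image of $X(k)$.
\end{enumerate}
\end{theorem}

\subsection{Three conjugate surfaces}
Let $\mathbb E = \Res_{E_0/\Q} \A^1$.
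Over $N_0$ this affine space has coordinates $z_1,z_2,z_3$, which are permuted by $S_3$.
For $\{i,j,l\} = \{1,2,3\}$ put
\[ t = z_1+z_2+z_3, \qquad \gamma_i = -(z_j - z_l)^2, \qquad \Psi_i = \gamma_i(\gamma_i + t^2)^2. \]
The $\Psi_i$ are homogeneous of degree $6$.
They have two further properties.
\begin{enumerate}
\item[(a)] Let $\eta = (z_2-z_3)/\sqrt{-3}$.
Then $(z_1, \eta, t)$ is a coordinate system defined over $E_0$.
We have $\gamma_1 = 3\eta^2$, so $\Psi_1$ is a polynomial in $\eta$ and $t$ only.
\item[(b)] All three $\Psi_i$ lie in the square of the ideal $(z_2,z_3)$.
Indeed this ideal contains $z_2-z_3$, $\gamma_2+t^2$ and $\gamma_3+t^2$.
\end{enumerate}

Let $P = \{t=1\} \times \A^1$, an affine $3$-space over $\Q$, and call the last coordinate $\nu$.
Given $\mu \in E_0$, consider the conjugate functions
\[ F_i = z_i + \mu_i \nu^2 \Psi_i \]
on $P_{N_0}$.
Their common zero scheme $\Sigma \subset P$ is defined over $\Q$.

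\begin{lemma} \label{lemm:mu}
There is $\mu \in E_0$ with $\mu_1 > 0$ such that $\Sigma$ is finite and $\Sigma(\R) = \emptyset$.
\end{lemma}
\begin{proof}
Since $E_0$ is dense in $\R \times \CC$, the elements with
\begin{equation} \label{eq:mu} \operatorname{Re} \mu_2 < 0 \quad\text{and}\quad |\mu_2| < 10^{-8} \mu_1 \end{equation}
are Zariski dense in $\mathbb E$.
We show that a general one works.

Let $(z,\nu) \in \Sigma(\CC)$.
Some $z_i$ is non-zero, so $\nu \ne 0$ and $z$ determines $\nu$ up to sign.
If $\Psi_i(z) = 0$ for some $i$, then $z_i = 0$ and $z_j - z_l \in \{0, \pm 1\}$, which leaves finitely many $z$.
Otherwise $z$ lies in the fiber over $[\mu_1:\mu_2:\mu_3]$ of the map $z \mapsto [z_1/\Psi_1 : z_2/\Psi_2 : z_3/\Psi_3]$.
This is a map between surfaces, so its general fiber is finite or empty.
Hence $\Sigma$ is finite for general $\mu$.

Now suppose that $(z,\nu)$ is a real point.
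Thus $\nu \in \R$ and
\[ z_2 = \alpha + \beta\sqrt{-1}, \qquad z_3 = \bar z_2, \qquad z_1 = 1 - 2\alpha, \]
with $\alpha, \beta \in \R$.
Put $d = z_3 - z_1 = 3\alpha - 1 - \beta\sqrt{-1}$ and $p = d(d-1)(d+1)$.
Then $\Psi_1 = 4\beta^2(1+4\beta^2)^2$ and $\Psi_2 = -p^2$, so the equations $F_1=F_2=0$ read
\begin{equation} \label{eq:real} 2\alpha - 1 = \mu_1 \nu^2 \Psi_1, \qquad z_2 = \mu_2 \nu^2 p^2. \end{equation}
The first gives $\alpha \ge 1/2$.
Hence $z_2$, $\nu$ and $p$ are non-zero, $|d| \le 3|z_2|$ and $2\alpha - 1 \le 2|z_2|$.
Combining the last inequality with \eqref{eq:mu} and \eqref{eq:real}, we find that $\Psi_1 \le 2 \cdot 10^{-8} |p|^2$.

Let $\delta > 0$ be the distance from $d$ to $\{0, \pm 1\}$, and put $\lambda = |\beta|/\delta \le 1$.
Then
\[ \Psi_1^{1/2} = 2|\beta|(1+4\beta^2) \ge \tfrac14 |\beta|(|\beta|+2)^2 \ge \tfrac14 \lambda^3 \delta(\delta+2)^2 \ge \tfrac14 \lambda^3 |p|. \]
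Consequently $\lambda^6 \le 32 \cdot 10^{-8}$, and so $\lambda < 1/10$.
Each of $d$ and $d \pm 1$ therefore makes an angle less than $\arcsin(1/10)$ with the real axis.
Since $|\beta| \le \lambda|d| \le 3\lambda|z_2|$, the number $z_2$ makes an angle less than $\arcsin(3/10)$ with the positive real axis.
By the second equation in \eqref{eq:real},
\[ |\arg \mu_2| < 6\arcsin(1/10) + \arcsin(3/10) < \pi/2. \]
This contradicts \eqref{eq:mu}.
\end{proof}

We fix such a $\mu$.
By (a), each $F_i$ is part of a coordinate system on $P_{N_0}$.
No two of them are proportional, so $\{F_i = F_j = 0\}$ is a curve.
By (b) and Nakayama's lemma, the line $\{z_i=z_j=0\}$ is an open and closed subscheme of this curve.
Write
\[ \{F_i = F_j = 0\} = \{z_i = z_j = 0\} \amalg \Gamma_{ij}. \]
On the line we have $F_l = 1$, again by (b).
Hence any two of the three curves $\Gamma_{ij}$ have scheme-theoretic intersection $\Sigma_{N_0}$.
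Let $T_i = \Gamma_{ij} \cup \Gamma_{il}$ be the scheme-theoretic union.

\begin{lemma} \label{lemm:spinors}
There are $N_0$-morphisms $c_i: T_i \to \scr C$, for $i=1,2,3$, which are permuted by $S_3$.
\end{lemma}
\begin{proof}
The residue fields of $\Sigma$ are number fields without real places, so $\scr C$ has points over them.
Since $\scr C$ is smooth and $\Sigma$ is finite, there is a $\Q$-morphism $\Sigma \to \scr C$.
By Lemma \ref{lemm:straighten}, its base change to $N_0$ extends to $c_{12}: \Gamma_{12} \to \scr C$.
The group $S_3$ acts simply transitively on ordered pairs of distinct indices.
Taking Galois conjugates of $c_{12}$ we thus obtain $c_{ij}: \Gamma_{ij} \to \scr C$ for every ordered pair $(i,j)$.
These maps all agree on $\Sigma_{N_0}$, so $c_{ij}$ and $c_{il}$ glue to the desired map $c_i$.
\end{proof}

\subsection{The variety}
Embed $W$ in a projective space with homogeneous coordinates $\xi_a$.
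The functions $\xi_a\xi_b/\sum_c \xi_c^2$ embed $W^\circ = W \setminus \{\sum_c \xi_c^2 = 0\}$ as a closed subvariety of an affine space $\A^e$, whose coordinates we call $w_1, \dots, w_e$.
We have $W^\circ(\Q) = W(\Q)$, and $p_0 = \sum_a w_a^2 - 1$ vanishes on $W^\circ$.
Extend $p_0$ to a system of generators $p_0, p_1, \dots$ of the ideal of $W^\circ$.
On $B = (\mathbb E \times \A^e)_k$ consider the functions
\[ q = (t+1)^2 + \sum_b p_b(w)^2, \qquad f_i = z_i + \mu_i\, t\, (q/\eps)^2\, \Psi_i. \]
Here $q$ is defined over $k$, and the $f_i$ are conjugate functions defined over $N$.
Where $t = 0$ we have $f_i = z_i$.
Where $t \ne 0$ we have
\begin{equation} \label{eq:rho} f_i = t \cdot \rho^* F_i, \quad\text{with}\quad \rho(z,w) = (z/t,\ t^3q/\eps) \in P. \end{equation}

For $J \subset \{1,2,3\}$ define $B_J \subset B_N$ by
\[ B_\emptyset = B_N, \qquad B_{i} = \{f_i = 0\}, \qquad B_J = \{z_j = 0 \text{ for } j \in J\} \text{ if } |J| \ge 2. \]
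By (a), $(f_1,\eta,t,w)$ is a coordinate system on $B_E$.
Hence every $B_J$ is an affine space of dimension $e+3-|J|$.
As before, (b) yields
\begin{equation} \label{eq:strata} \{f_i = f_j = 0\} = B_{ij} \amalg \rho^{-1}\Gamma_{ij}, \qquad f_l|_{B_{ij}} = z_l. \end{equation}
In particular $\rho^{-1}\Gamma_{ij}$ is closed in $B_N$, and not just in $\{t \ne 0\}$.
Moreover $B_{ij} \cap \{f_l = 0\} = B_{123}$, so that $B_{ij}$ is disjoint from $\rho^{-1}\Gamma_{il}$ and $\rho^{-1}\Gamma_{jl}$ as well.

\begin{construction} \label{cons:X}
Let $Y \subset B \times \Res_{E/k}(V_E)$ be the closed subscheme given over $N$ by
\[ h(u_i) = f_i, \qquad i=1,2,3. \]
On $\rho^{-1}T_i$ we have the family of Lagrangians $\Lambda_i = \Lambda(c_i \circ \rho)$.
Put
\[ D_{ij} = \{(b,u) \in Y_N \mid b \in \rho^{-1}\Gamma_{ij},\ u_i \in \Lambda_i(b),\ u_j \in \Lambda_j(b)\}. \]
The union of the three closed sets $D_{ij}$ is Galois invariant.
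Its complement is thus an open $k$-subscheme $Y^\circ \subset Y$.
Choose functions $\phi_1, \dots, \phi_m \in \scr O(Y)$ cutting out this union, and let
\[ X_0 = \Big\{ \sum_a \phi_a \lambda_a = 1 \Big\} \subset Y \times \A^m, \]
where the $\lambda_a$ are the coordinates on $\A^m$.
This is an affine $k$-scheme, and $X_0 \to Y^\circ$ is a torsor under a vector bundle.
\end{construction}

\subsection{Trivializations}
By a \emph{chart of index $i$} we mean an isometry of quadratic bundles on $B_N$
\[ (x_i,y_i): V \otimes \scr O \to \scr O^4 \oplus \scr O^4, \qquad h = x_i \cdot y_i, \]
such that $\Lambda_i = \{x_i = 0\}$ over $\rho^{-1}T_i$.
Applying a chart to $u_i$, we regard $x_i$ and $y_i$ as maps $Y_N \to \A^4$.

\begin{lemma} \label{lemm:charts}
Charts exist.
For any choice of one chart of each index, the map
\[ \pi = (x_1,x_2,x_3): (X_0)_N \to \A^{12}_N \]
is an affine fibration.
\end{lemma}
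\begin{proof}
Write $c_i = g(r)c_0$ as in Lemma \ref{lemm:straighten}.
Since $\rho^{-1}T_i$ is closed in $B_N$, the map $r \circ \rho$ extends to $\tilde r: B_N \to \A^m$.
We obtain a chart by composing $g(\tilde r)^{-1}$ with constant hyperbolic coordinates in which $\Lambda(c_0) = \{x=0\}$.

In terms of three charts, $Y_N$ is given by the equations $x_i \cdot y_i = f_i$, and
\[ D_{ij} = \{b \in \rho^{-1}\Gamma_{ij},\ x_i = x_j = 0\}. \]
Consider a point of $\A^{12}_N$, and let $J$ be the set of those $i$ for which $x_i$ vanishes there.
On the fiber, the equations with $i \in J$ say that $f_i = 0$.
By \eqref{eq:strata}, what remains of this locus after deleting the $D_{ij}$ is exactly $B_J$.
The equations with $i \notin J$ are independent affine-linear conditions on the $y_i$.
Hence the fiber of $Y^\circ_N$ is a torsor under a vector bundle of rank $9+|J|$ over $B_J$.
It is therefore an affine space of dimension $e+12$.

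Since $Y$ is cut out by three equations in $\A^{e+27}$, it follows that $Y^\circ$ is a local complete intersection of pure dimension $e+24$.
By miracle flatness, $Y^\circ_N \to \A^{12}_N$ is flat.
Passing to the torsor $X_0$ preserves flatness, and the fibers remain affine spaces.
\end{proof}

\begin{proposition} \label{prop:trivial}
For $m$ large, $X_0 \times \A^m$ becomes an affine space over $L$ and also over $E$.
\end{proposition}
\begin{proof}
By Lemma \ref{lemm:spinors}, Galois conjugates of charts are charts.

We first work over $L$.
Choose a chart of index $1$, and take its conjugates under $(123)$ for the other indices.
Then $\pi$ descends to a flat morphism
\[ (X_0)_L \to \Res_{N/L}\A^4 \simeq \A^{12}_L. \]
Over a point whose residue field contains $N$, the fiber is an affine space by Lemma \ref{lemm:charts}.
At any other point the set $J$ in the above proof is invariant under $(123)$, so it is empty or everything.
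The fiber of $Y^\circ$ is then a vector bundle torsor over $B$ or over $\{z=0\}$, and both are affine spaces over $k$.
So we have an affine fibration, and Theorem \ref{thm:asanuma} applies.

Now we work over $E$.
Choose charts of indices $1$ and $2$, and take for index $3$ the conjugate of the latter under $(23)$.
By Lemma \ref{lemm:charts} and Theorem \ref{thm:asanuma}, there is $X_1 = X_0 \times \A^{m'}$ such that $(X_1)_N \to \A^{12}_N$ is a trivial affine space bundle.
The last two components of this map descend to a flat morphism
\[ \pi' = (x_2,x_3): (X_1)_E \to \Res_{N/E}\A^4 \simeq \A^8_E. \]
Over $N$ the map $\pi'$ is a trivial affine space bundle too.
So its fiber over a point whose residue field contains $N$ is an affine space.
At any other point, $x_2$ and $x_3$ are both non-zero or both zero.

In the first case the fiber of $Y$ meets no $D_{ij}$.
It is a vector bundle torsor over
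\[ \{h(u_1) = f_1\} \subset B \times V, \]
which is an affine space because $f_1$ is a coordinate over $E$.
In the second case, \eqref{eq:strata} shows that the fiber of $Y^\circ$ is a vector bundle over
\[ \{h(u_1) = z_1\} \subset B_{23} \times V, \]
which is again an affine space over $E$.
Thus $\pi'$ is an affine fibration, and we conclude by Theorem \ref{thm:asanuma}.
\end{proof}

\subsection{Rational points}
Put $X = X_0 \times \A^m$, with $m$ as in Proposition \ref{prop:trivial}.
This variety is smooth and geometrically integral.
By resolution of singularities it has a smooth projective compactification $\bar X$ on which $q$ and all the $w_a$ extend to morphisms to $\P^1$.
Recall the field $K \supset k$ from \S\ref{subsec:puiseux}.
The implicit function theorem over the fields $\Q((\eps^{1/m}))$ shows that $X(K)$ is dense in $\bar X(K)$ for the valuation topology.

\begin{lemma} \label{lemm:wall}
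Let $x \in \bar X(K)$.
\begin{enumerate}
\item If $v(q(x)) > 0$, then $w(x)$ is integral and reduces to a point of $W^\circ(\Q)$.
\item We have $v(q(x)) \ne 1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
All the conditions involved are open and closed, so by density we may assume that $x \in X(K)$.
Let $(z,w,u) \in Y(K)$ be its image; here $z \in K_E$ and $u \in K_E^8$.

(1) Leading terms cannot cancel in a sum of squares.
So $v(t+1) > 0$, and $v(p_b(w)) > 0$ for all $b$.
The case $b=0$ shows in the same way that $w$ is integral.
The claim follows.

(2) Suppose that $v(q) = 1/2$.
As just seen, $t$ reduces to $-1$.
Thus $t<0$, and $\nu = t^3q/\eps$ has $v(\nu^2) = -1$.
Put $\zeta = z/t$ and $\gamma = 3\eta(\zeta)^2 \ge 0$.
By \eqref{eq:rho}, in the ordered field $K_E$ we have
\[ h(u) = t \cdot \big(\zeta + \mu\nu^2\gamma(\gamma+1)^2\big). \]
The left hand side is non-negative.
To reach a contradiction it thus suffices to show that $\zeta + \mu\nu^2\gamma > 0$.

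Write $\zeta = 1/3 + \zeta'$, with $\zeta'$ of trace zero.
If $v(\zeta') > 0$ then $\zeta > 0$ and we are done.
So let $v(\zeta') \le 0$.
The $\Q$-linear map $\eta: E_0 \to E_0$ has kernel $\Q$, because an element of $E_0$ with $z_2=z_3$ is rational.
Hence $\eta$ does not kill the leading coefficient of $\zeta'$, and $v(\eta(\zeta)) = v(\zeta')$.
We find that
\[ v(\mu\nu^2\gamma) = -1 + 2v(\zeta') < v(\zeta') \le v(\zeta). \]
So the sign of the sum is that of $\mu\nu^2\gamma$, which is positive.
\end{proof}

\begin{remark}
The lemma depends on $K$ not containing $\theta$.
Over a field containing $\theta$, the functions $z_1$ and $\eta$ are independent coordinates, so that $z_1$ can be large while $\eta$ is small.
\end{remark}

Define $\spe: \bar X(K) \to W(\Q) \amalg \{*\}$ by sending $x$ to the reduction of $w(x)$ if $v(q(x)) > 1/2$, and to $*$ if $v(q(x)) < 1/2$.

\begin{proposition} \label{prop:sp}
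The map $\spe$ is constant on $R$-equivalence classes.
\end{proposition}
\begin{proof}
Let $\varphi: \P^1_K \to \bar X$ be a morphism with $\spe(\varphi(0)) = \omega \in W(\Q)$.
It suffices to show that $\spe(\varphi(\infty)) = \omega$.

Suppose first that $\spe(\varphi(\infty)) = *$.
Then $\psi = q \circ \varphi$ is a non-constant rational function with $v(\psi(0)) > 1/2 > v(\psi(\infty))$.
By (G1) we have $v_r(\psi) = 1/2$ for some $r \in \Q$.
By (G2) there is $b \in \Q$ with $v(\psi(\eps^r b)) = 1/2$, contradicting Lemma \ref{lemm:wall}(2).
The same argument applies after any reparametrization of $\P^1_K$ fixing $0$.
Hence $v(q) > 1/2$ on all of $\varphi(\P^1(K))$.

By Lemma \ref{lemm:wall}(1) and (G2), we therefore have $v_r(w_a \circ \varphi) \ge 0$ for all $a$ and $r$, and the reductions $(w_a \circ \varphi)_r$ define a rational map $\P^1_\Q \dashrightarrow W^\circ$.
By our assumption on $W$, these reductions are constant.

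Suppose now that $\spe(\varphi(\infty))$ differs from $\omega$ in the coordinate $w_a$, and put $\psi = w_a \circ \varphi - \omega_a$.
The function $r \mapsto v_r(\psi)$ is non-negative.
By (G1) it is zero for $r \ll 0$ and positive for $r \gg 0$.
Let $r$ be its largest zero.
The slope to the right of $r$ is positive, so $\psi_r$ is non-constant by (G3).
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Proposition \ref{prop:trivial}.
By Proposition \ref{prop:sp}, $\spe$ induces a map on $\bar X(k)/R$.
Since $X(k) \to Y^\circ(k)$ is surjective, it remains to find enough points of $Y^\circ(k)$.

The point $z=w=u=0$ lies over $B_{123}$, so it belongs to $Y^\circ$.
The value of $q$ there is a positive rational number, so this point maps to $*$.
Given $\omega \in W(\Q)$, put
\[ u = (\theta - \theta^2/12, 0, \dots, 0), \qquad z = h(u) = -\tfrac13 + \tfrac1{72}\theta + \theta^2, \qquad w = \omega. \]
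Then $t=-1$ and $q = 0$, so $f_i = z_i = h(u_i)$.
These values are non-zero, so the point lies on no $D_{ij}$.
It maps to $\omega$.
\end{proof}

\section{Applications} \label{sec:app}
In \S\ref{subsec:transfer} we record a transfer argument, which we apply to the variety $X$ in \S\ref{subsec:X}.
In \S\ref{subsec:all-fields} we use it again to treat arbitrary perfect fields.

\subsection{Extensions of consecutive degrees} \label{subsec:transfer}
We point $\P^1$ at $\infty$.
The collapse maps in the following proof are the ones which define Morel's monogeneic transfers; see \cite[\S2]{Bac}.

\begin{lemma} \label{lemm:transfer}
Let $S$ be a smooth affine scheme over a perfect field and $\scr Y \in \Spc(S)_*$.
Let $S_n, S_{n+1} \subset \A^1_S$ be closed subschemes which are finite \'etale over $S$, of degrees $n \ge 1$ and $n+1$.
If $\scr Y$ becomes contractible over $S_n$ and over $S_{n+1}$, then $\P^1 \wedge \scr Y$ is contractible.
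\end{lemma}
\begin{proof}
For $j = n, n+1$, the subscheme $S_j$ is cut out by a monic polynomial $p_j$, which defines a pointed endomorphism of $\P^1_S$.
Its composite with the equivalence $\P^1 \to \P^1/(\P^1 \setminus 0)$ factors through $\P^1/(\P^1 \setminus S_j)$.
By homotopy purity \cite[\S3, Theorem 2.23]{MV}, the latter is $\P^1 \wedge (S_j)_+$.
Our assumption and the projection formula give $(S_j)_+ \wedge \scr Y \simeq *$.
Hence $p_j \wedge \scr Y$ is null.
Since $p_j$ is linearly homotopic to $x^j$, so is $x^j \wedge \scr Y$.

By \cite[\S3]{Caz}, the class of a pointed rational function in the group $[\P^1,\P^1]$ is determined by the stable isomorphism class and the determinant of its B\'ezout matrix, and addition corresponds to block sum.
The B\'ezout matrix of $x^j$ is antidiagonal with entries $1$.
Consequently
\[ [x^{n+1}] = [x^n] + [(-1)^n x] \]
over the base field, and so also over $S$.
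Smashing with $\scr Y$ is a group homomorphism.
It follows that the equivalence $((-1)^n x) \wedge \scr Y$ is null, which proves the lemma.
\end{proof}

\subsection{Consequences for the variety $X$} \label{subsec:X}
Let $X$ be as in Theorem \ref{thm:main}, with $W(\Q)$ infinite.
Choose any $k$-point as base point.

\begin{corollary} \label{cor:suspension}
The motivic space $\P^1 \wedge X$ is contractible.
The group $\underline{\pi}_0(\Sigma^\infty_{S^1} X)(k)$ has infinite rank; in particular $\Sigma^n X$ is not contractible for any $n$.
\end{corollary}
\begin{proof}
The first claim is Lemma \ref{lemm:transfer}, for the extensions $L$ and $E$ of degrees $2$ and $3$.

For the second, let $M$ be the birational sheaf whose value on a connected $U$ is the free abelian group on $\bar X(k(U))/R$.
By \S\ref{subsec:birational} it is strictly homotopy invariant and receives a map from $X$.
This yields homomorphisms
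\[ \mathbb Z[X(k)] \to \underline{\pi}_0(\Sigma^\infty_{S^1} X_+)(k) \to M(k) = \mathbb Z[\bar X(k)/R] \]
with the evident composite.
Its image has infinite rank by Theorem \ref{thm:main}(2).
Passing from $X_+$ to $X$ only removes a summand $\mathbb Z$.
\end{proof}

There is also a consequence for the linearization problem.

\begin{corollary}
Some affine space over $k$ has an involution which is linearizable over $L$, but is not stably birational to a linear involution over $k$.
\end{corollary}
\begin{proof}
The variety $\Res_{L/k}(X_L)$ is an affine space over $k$.
The automorphism of $L/k$ induces an involution on it, which over $L$ becomes the swap on $\A^n \times \A^n$.
The twist of this action by $L/k$ is $X \times X$, which is not stably rational by \S\ref{subsec:R}.
But twisting preserves equivariant birational maps, and twists of linear actions are affine spaces by Hilbert's Theorem 90.
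\end{proof}

\subsection{Arbitrary base fields} \label{subsec:all-fields}
If we ask only for a motivic space, rather than a variety, then an example can be taken from the theory of transformation groups.

\begin{theorem} \label{thm:all-fields}
Let $k$ be any perfect field.
There is a compact object $\scr X \in \Spc(k)_*$ with $\P^1 \wedge \scr X \simeq *$ and $\Sigma^\infty_{S^1} \scr X \ne 0$.
In particular $\sigma^\infty: \SHS(k)_{\ge 0} \to \SH(k)$ is not conservative.
\end{theorem}
\begin{proof}
Let $G = A_5$.
By \cite{FR} there is a finite acyclic $2$-dimensional $G$-complex $\Delta$ without fixed points.
Every proper subgroup $H \subset G$ is solvable, and so $\Delta^H$ is acyclic \cite{CD}; see also \cite[\S4]{OS}.
Let $\tilde\Delta$ be the cofiber of $\Delta_+ \to S^0$.
Then $(\Sigma\tilde\Delta)^H$ is contractible for all proper $H$.
Hence $\Sigma\tilde\Delta$ is equivariantly contractible when restricted to any proper subgroup.

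In every characteristic, $G$ embeds into $\mathrm{PGL}_2(\bar k)$.
Pull back $\P^1 \to \P^1/G$ along a separable double cover of $\P^1/G$ by an elliptic curve, and normalize.
The result is connected, since $G$ has no subgroup of index $2$.
Over some finite extension of $k$ we thus obtain a Galois $G$-cover $C' \to C$ of geometrically connected smooth projective curves of positive genus.
We view them as $k$-schemes.
Let $S \subset C$ be a dense affine open subset over which the cover is \'etale, with preimage $S'$.
The subgroups $A_4$ and $D_{10}$ of $G$ have indices $5$ and $6$.
Shrinking $S$, we may assume that $S'/A_4$ and $S'/D_{10}$ embed into $\A^1_S$.

Let $c$ be the colimit-preserving functor from $G$-spaces to $\Spc(S)$ with $c(G/H) = S'/H$.
Pullback to $S'/H$ corresponds to restriction to $H$.
Hence Lemma \ref{lemm:transfer} applies to $c(\Sigma\tilde\Delta)$.
Let $p$ be the structure map of $S$ and put $\scr X = p_\# c(\Sigma\tilde\Delta)$.
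This is a compact object, and $\P^1 \wedge \scr X \simeq *$ by the projection formula.

For a connected smooth $k$-variety $U$, let $M(U)$ be the free abelian group on $C(U)$, modulo those morphisms which lift to $C'/H$ for some proper subgroup $H$.
A rational map from a smooth variety to a smooth projective curve of positive genus is everywhere defined, and is constant along affine lines.
So $M$ is birational and $\A^1$-invariant, hence strictly homotopy invariant.
The inclusion $S \to C$ does not lift to any $C'/H$ with $H$ proper, and so defines a non-zero element of $M(S)$.
This element vanishes on $c(\Delta)$, since all vertices of $\Delta$ have proper stabilizers.
It therefore comes from a non-zero class in $\tilde H^0(p_\# c(\tilde\Delta), M) = [\Sigma^\infty_{S^1}\scr X, \Sigma M]$.
\end{proof}

\end{document}
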